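\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,bm,fullpage,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{setup}[theorem]{Setup}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bC}{\mathbb C}\newcommand{\bF}{\mathbb F}\newcommand{\bG}{\mathbb G}
\newcommand{\bH}{\mathbb H}\newcommand{\bL}{\mathbb L}\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}\newcommand{\bU}{\mathbb U}\newcommand{\bW}{\mathbb W}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathscr A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}\newcommand{\fp}{\mathfrak p}
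\newcommand{\Mbar}{\overline M}\newcommand{\Zbar}[1]{\overline{Z(#1)}}
\newcommand{\cris}{\mathrm{cris}}\newcommand{\dR}{\mathrm{dR}}
\newcommand{\sep}{\mathrm{sep}}\newcommand{\Css}{C_{\mathrm{ss}}}
\newcommand{\Cord}{C_{\mathrm{ord}}}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}\DeclareMathOperator{\pr}{pr}

\begin{document}
\title{Counting Picard rank jumps of ordinary K3 surfaces and uniform $S$-integrality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a generically ordinary curve, lying on no special divisor, in the mod $p$ fibre of a GSpin Shimura variety of dimension $b\ge3$. Jiang and Shankar proved that, for a finite set $S\subset C$, the curve $C\setminus S$ meets the special divisor $Z(m)$ for all large $m$ prime to $p$. We find the order of magnitude of this intersection: for every large $m$, divisible by $p$ or not, the fibre product of $C\setminus S$ and $Z(m)$ has $\asymp m^{b/2}$ points, counted without multiplicity.

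It follows that $C\setminus S$ misses $Z(m)$ for only $O(|S|^{2/(b+2)}\log|S|)$ integers $m$, uniformly in $S$, and this exponent is optimal. It also follows that $\asymp X^{b/2+1}$ points of $C$ lie on some $Z(m)$ with $m\le X$.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Main results}
This paper counts the fibres at which the Picard rank jumps in a family of K3 surfaces over $k=\overline{\bF}_p$, where $p$ is odd. Let $\mathscr X\to C$ be a polarized family over a smooth connected curve, generically ordinary and not isotrivial. Write $\Pic_\eta$ for the Picard lattice of the geometric generic fibre. We assume that it has rank $\rho\le17$ and discriminant prime to $p$. Call a class in $\Pic(\mathscr X_P)$ \emph{new} if it is nonzero and orthogonal to $\Pic_\eta$.

\begin{theorem}\label{thm:K3}
\begin{enumerate}
\item For large $X$, the number of points $P\in C(k)$ that carry a new class $\alpha$ with $|\alpha^2|\le X$ is $\asymp X^{11-\rho/2}$.
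\item Suppose that $\Pic_\eta$ has no proper even overlattice, and let $S\subset C(k)$ be finite. For every large integer $m$, the number of pairs $(P,\alpha)$, with $P\notin S$ and $\alpha$ a new class of square $-2m$, is $\asymp m^{10-\rho/2}$.
\end{enumerate}
\end{theorem}

We deduce this from a theorem on Shimura varieties. Let $L$ be a maximal quadratic lattice of signature $(b,2)$, self-dual at $p$, with $b\ge3$. Let $M/k$ be the special fibre of the associated GSpin Shimura variety. A point $x\in M(k)$ has a positive definite lattice $(L_x,Q)$ of special endomorphisms, and the special divisor $Z(m)\to M$ parametrizes the pairs $(x,v)$ with $v\in L_x$ and $Q(v)=m$. In the next three theorems, $C$ is a smooth connected curve over $k$, not necessarily proper, with a non-constant map to $M$ whose image meets the ordinary locus and lies on no special divisor.

\begin{theorem}\label{thm:main}
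Let $S\subset C(k)$ be finite, and put
\[
N_S(m)=\#\{(P,v): P\in C(k)\setminus S,\ v\in L_P,\ Q(v)=m\}.
\]
Then $N_S(m)\asymp m^{b/2}$ for all sufficiently large integers $m$.
\end{theorem}

The main theorem of Jiang and Shankar \cite[Theorem 1.2]{JS} says that $N_S(m)\ge1$ for all large $m$ prime to $p$. In Diophantine terms, only finitely many prime-to-$p$ integers belong to the set
\[
\mathcal I(S)=\{m\ge1:(C\setminus S)\cap Z(m)=\emptyset\}
\]
of those $m$ for which $C$ is an $S$-integral point of $M\setminus Z(m)$. We bound the whole set, in terms of the cardinality of $S$ alone.

\begin{theorem}\label{thm:uniform}
For every finite set $S\subset C(k)$ with $|S|\ge2$,
\[
\#\mathcal I(S)\ll |S|^{2/(b+2)}\log|S|,
\]
and every $m\in\mathcal I(S)$ satisfies $m\ll_\epsilon|S|^{4/(b+2)+\epsilon}$. The implied constants do not depend on $S$. There are arbitrarily large sets $S$ with $\#\mathcal I(S)\gg|S|^{2/(b+2)}$.
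\end{theorem}

We can also count the points $P$ themselves, forgetting $v$. Let $m(P)$ be the least $m$ such that $P$ lies on $Z(m)$, with $m(P)=\infty$ if there is none.

\begin{theorem}\label{thm:points}
Let $X$ be sufficiently large.
\begin{enumerate}
\item We have $\#\{P\in C(k):m(P)\le X\}\asymp X^{b/2+1}$. For $m$ in a set of positive lower density, $\gg m^{b/2}$ points of $C$ lie on $Z(m)$ and on no earlier special divisor.
\item Uniformly for $0<\delta<1$, all but $O(\delta X)$ integers $m\in[X,2X]$ satisfy
$\#(C\cap Z(m))\gg\delta^{(b-1)/2}m^{b/2}$.
\item Every large $m$ satisfies $\#(C\cap Z(m))\gg_\epsilon m^{(b+2)/4-\epsilon}$.
\end{enumerate}
\end{theorem}

\begin{remark}
We expect that $\#(C\cap Z(m))\asymp m^{b/2}$ for \emph{every} large $m$, but we do not prove this. To pass from Theorem \ref{thm:main} to that statement one must control the points of $C$ with many special endomorphisms of the same degree, which is a problem of unlikely intersections in characteristic $p$.
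\end{remark}

\begin{remark}
The hypothesis $b\ge3$ is also the standing hypothesis of \cite{MST}, whose estimates are used in \cite{JS}. Theorem \ref{thm:main} is false for $b=1$, where $Z(m)$ can consist of supersingular points. We do not treat $b=2$.
\end{remark}

\subsubsection{Earlier work on Picard rank jumps}
The comparison of global and local intersection numbers in this subject goes back to Chai--Oort \cite{CO} and Charles \cite{Cha}. It was carried out for K3 surfaces over number fields in \cite{SSTT}. For ordinary families in characteristic $p$, infinitely many jumps were found by Maulik--Shankar--Tang \cite{MST} when $C$ is proper, and by Tayou \cite{Ta} in general. Huang \cite{Hu} restricted $m$ to a square class, and \cite{JS} reached individual $m$. Non-ordinary families are studied in \cite{J1} and \cite{JSY}. These theorems assert that certain sets are non-empty or infinite, and give no rate of growth for the number of points. Over $\bC$, the count with multiplicities is due to Tayou \cite{Ta20}.

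\subsection{Method of proof}
The intersection number of $C$ with $Z(m)$ has order $m^{b/2}$. We must show that a positive proportion of it comes from ordinary points outside $S$, and from branches of $Z(m)$ that meet $C$ with bounded multiplicity. There are three steps.

\subsubsection{Supersingular points}
These contribute to the main term. In \cite{MST} and \cite{JS} their share is bounded, for $p\nmid m$, by explicit computation in deformation spaces. We use positivity instead, which works for all $m$. The derivatives of order $O(m^{(b-1)/2})$ of the equation of $Z(m)$ form a linear system with no ordinary base points, and at supersingular points they vanish almost as much as the equation does. By counting ordinary CM points we show that this system has large volume. Siu's criterion then gives the required inequality for all curves outside a closed subset depending on $m$, and a Hecke correspondence moves $C$ out of that subset. Differentiating a section in order to remove small multiplicities is a familiar device; see for instance \cite{EKL}. The density of ordinary Hecke orbits, which \cite{MST} derives from Picard rank jumps, is an input here, through van Hoften's independent proof \cite{vH}.

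\subsubsection{High tangency at a fixed point}
Jiang and Shankar discovered that formal special endomorphisms span an algebraic subspace, and applied the subspace theorem. We follow their idea, but identify this subspace as the kernel of an idempotent in $F\otimes\bQ_p$ for a number field $F$. A norm inequality in $F$ then replaces the subspace theorem.

\subsubsection{Multiplicities at varying points}
In characteristic $p$, infinitely many ordinary points can be points of high tangency, because Serre--Tate parameters can be $p$-th powers along $C$. We show that such branches have small total degree. According to the field $F$, we either divide the special endomorphism by an element of $F$, or lift $C$ to characteristic zero and count there.

\subsection*{Organization of the paper}
Section \ref{sec:prelim} collects the results that we quote. Section \ref{sec:AIT} states the local estimates, Theorem \ref{thm:local}, and derives the theorems above from them. Section \ref{sec:alg} constructs $F$, and Section \ref{sec:decay} bounds tangency at a fixed point. Sections \ref{sec:ss} and \ref{sec:ord} treat supersingular and ordinary points. Theorem \ref{thm:local} is proved in Section \ref{sec:end}.

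\section{Preliminaries}\label{sec:prelim}
Put $W=W(k)$, and identify an algebraic closure of $W[1/p]$ with $\bC$.

\subsection{GSpin Shimura varieties and special divisors}
Our references are \cite{MP16} and \cite[\S4]{AGHMP}. Choose a small level that is hyperspecial at $p$ and lies in the units of the Clifford algebra of $L\otimes\widehat\bZ$. Let $\cM/W$ be the smooth canonical model, with special fibre $M$ and Kuga--Satake abelian scheme $\cA$. The map from $\cM$ to the Siegel moduli space is finite. Each realization $\bH_?$ of $\cA$ (Betti, de Rham, $\ell$-adic or crystalline) comes with a subobject $\bL_?\subset\End(\bH_?)$ of rank $b+2$, on which $v\circ v=Q(v)$. Put $\langle v,w\rangle=\tr(vw)/\rk\bH_?$, so that $\langle v,v\rangle=Q(v)$. The orthogonal projection $\bm\pi:\End(\bH_?)_\bQ\to\bL_{?,\bQ}$ is compatible with the comparison isomorphisms.

A \emph{special endomorphism} is an endomorphism of a pullback of $\cA$ whose realizations lie in $\bL_?$. A \emph{formal special endomorphism} is an endomorphism of a pullback of $\cA[p^\infty]$ whose crystalline realization lies in $\bL_\cris$. The scheme $\cZ(m)$ of special endomorphisms with $Q(v)=m$ is finite and unramified over $\cM$, and $Z(m)$ is its special fibre. At $x\in M(k)$, the deformation locus of a nonzero $v\in L_x$ is cut out by one equation $f_v$. Regarded as a divisor, $\cZ(m)$ has local equation $\prod_{Q(v)=m}f_v$.

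If $x$ is not supersingular, then $\rk L_x\le b$. If $x$ is supersingular, then $\rk L_x=b+2$ and $L_x\otimes\bZ_\ell\simeq L\otimes\bZ_\ell$ for all $\ell\ne p$; see \cite{MP15} and \cite[\S7.2]{HP}.

\subsection{The ordinary locus}
Let $U\subset M$ be the ordinary locus. The formal special endomorphisms at its geometric points form a lisse $\bZ_p$-sheaf $T$ of rank $b$, corresponding to the slope zero graded piece of $\bL_\cris$. We use three facts.

\smallskip\noindent\textbf{(O1)} (\cite{No}, \cite{SZ}; see also \cite[\S3]{MST}.) The completion of $\cM$ at $x\in U(k)$ is a formal torus with character group $T_x$. If $q_v$ is the character attached to $v\in T_x$, the deformation locus of $v$ is $q_v=1$. The identity is the canonical lift, to which all endomorphisms of $\cA_x$ extend.

\smallskip\noindent\textbf{(O2)} (Kummer theory; see \cite[\S2]{Ch}.) Over $U$, the group $\cA[p^\infty]$ is an extension of an \'etale group by a multiplicative one, and $T$ acts on both. The obstruction for $w\in T$ to respect the extension is a Kummer class. Modulo $p^n$ it is represented, \'etale locally on the finite \'etale cover $T/p^n$ of $U$, by a tuple of units taken modulo $p^n$-th powers. Let $y$ be a point of $U$ with values in a field $K$. Then $w\in T_{\bar y}$ is defined over $K^\sep$ if and only if, for every $n$, these units are $p^n$-th powers in $K^\sep$. We write $\Lambda(y)$ for the module of such $w$.

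\smallskip\noindent\textbf{(O3)} (\cite{vH}.) The prime-to-$p$ Hecke orbit of any $x\in U(k)$ is Zariski dense in $M$.

\subsection{Toroidal compactifications}
Let $\cM^\Sigma/W$ be a smooth projective toroidal compactification \cite{MP19}, with special fibre $M^\Sigma$. Let $\Zbar m$ be the closure of the divisor $Z(m)$. The line bundle $\omega$ of weight one modular forms extends to $\cM^\Sigma$. A power of it is pulled back from an ample bundle on the minimal compactification, compatibly with prime-to-$p$ Hecke correspondences. The following description of the boundary comes from \cite{MP19}, \cite{HM}, \cite{BZ} and \cite[\S2]{Ta}.

\smallskip\noindent\textbf{(B1)} A cusp corresponds to an isotropic plane $J$ or an isotropic line $I$ in $L_\bQ$. For a curve entering that cusp, the logarithm of the local monodromy of $\bL_\ell$ is a nonzero element of $\bigwedge^2J$ or of $I\wedge I^\perp$. It is therefore a skew operator of rank two.

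\smallskip\noindent\textbf{(B2)} Let $R$ be the complete local ring of $M^\Sigma$ at a closed point of a boundary stratum of codimension one. There are a positive definite integral lattice $D$ of rank at most $b-1$, a group scheme $E$, and a homomorphism $\xi:D\to E(R)$ such that on $\Spec R$
\[
\Zbar m=\sum_{\lambda\in D,\ Q(\lambda)=m}\{\xi(\lambda)=0\}.
\]
For a line, $E=\bG_m$. For a plane, $E$ is the universal elliptic curve over a modular curve, and the abelian part of the degenerating Kuga--Satake scheme is isogenous to a power of $E$. The map defined by $\xi$ from $\Spf R$ to the torus or Kuga--Sato variety $\Hom(D,E)$ is formally smooth.

\subsection{Counting lattice vectors}
Write $r_D(m)=\#\{v\in D:Q(v)=m\}$. The next lemma is the circle method for quadratic forms in at least five variables; see \cite{HB}, and \cite{Sa} for congruence conditions.

\begin{lemma}\label{lem:circle}
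Let $D$ be a nondegenerate integral lattice of rank $b+2$. Fix $f\in C_c^\infty(D_\bR)$ and a compact open set $\Omega\subset D\otimes\bZ_p$. As $m\to\infty$,
\[
\sum_{v\in D\cap\Omega,\ Q(v)=m}f(v/\sqrt m)=\Bigl(\sigma_\infty(f)\,\sigma_p(\Omega,m)\prod_{\ell\ne p}\sigma_\ell(D\otimes\bZ_\ell,m)+o(1)\Bigr)m^{b/2},
\]
where $\sigma_\infty$ and $\sigma_\ell(\cdot,m)$ are the measures $dv/dQ$ on the quadrics $Q=1$ and $Q=m$.
\end{lemma}

The product over $\ell\neq p$ is bounded. It is $\asymp1$ for $D$ in the genus of $L$, since a maximal lattice of rank at least five splits off a hyperbolic plane at every prime. For definite lattices $D,D'$ of rank $b+2$ in one genus, the lemma gives $r_D(m)-r_{D'}(m)=o(m^{b/2})$.

\begin{lemma}\label{lem:count}
Let $n\ge2$, and let $D$ be a positive definite integral lattice of rank at most $n$ on which $Q(v)\ge y>0$ for all $v\neq0$. With constants independent of $D$:
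\begin{enumerate}
\item $\sum_{1\le m\le X}r_D(m)\ll(X/y)^{n/2}$ and $r_D(m)\ll(m/y)^{(n-1)/2}$;
\item $r_D(m)\ll_\epsilon m^\epsilon(m/y)^{n/2-1}$;
\item $r_D(m)\ll(m/y)^{n/2-1}$ if $n\ge5$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume $m,X\ge y$. Part (1) follows by packing balls of radius $\sqrt y/2$ into a ball or a spherical shell. For the other parts recall that a Minkowski reduced basis $(e_i)$ satisfies $Q(\sum x_ie_i)\asymp_n\sum x_i^2Q(e_i)$.

For (2), replace $D$ by the span of its vectors with $Q=m$, so that $Q(e_i)\ll m$. There are $O((m/y)^{n/2-1})$ choices for $x_3,x_4,\dots$. After completing squares, each leaves an equation $u^2+\Delta w^2=a$ in integers, with $\Delta>0$ and $|a|\ll m^{O(1)}$. It has $O(m^\epsilon)$ solutions by the divisor bound.

For (3) we use G\"otze's theorem \cite{Go}: if a real positive definite form in $n\ge5$ variables has its eigenvalues in a fixed compact subset of $\bR_{>0}$, then the number of integer points with $Q\le s$ is the volume plus $O(s^{n/2-1})$, uniformly for $s\ge1$. In particular $Q=s$ has $O(s^{n/2-1})$ solutions. Enlarge $D$ to rank $n$ by an orthogonal sum, divide $Q$ by $y$, and apply this to the larger lattice with basis $e_i/\lfloor Q(e_i)^{1/2}\rfloor$.
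\end{proof}

\section{Arithmetic intersection theory}\label{sec:AIT}
\subsection{The global intersection number}
Let $c_L(m)$ be the absolute value of the $m$-th coefficient of the Eisenstein series of weight $1+b/2$ attached to $L$. Since $L$ is maximal and $b\ge3$, we have $c_L(m)\asymp m^{b/2}$ for all $m\ge1$. Borcherds' theory gives the following.

\begin{proposition}[{\cite[Proposition 4.10]{Ta}; see also \cite[Proposition 3.1]{JS}}]\label{prop:global}
For a proper curve $C'\to M^\Sigma$ that meets $M$, we have $C'\cdot\Zbar m=c_L(m)(C'\cdot\omega)+o(m^{b/2})$.
\end{proposition}

By the Hodge index theorem, general complete intersection curves span the numerical classes of curves. The proposition therefore says that
\begin{equation}\label{eq:class}
\Zbar m=c_L(m)\,\omega+o(m^{b/2})\quad\text{in }N^1(M^\Sigma)_\bR .
\end{equation}

\subsection{Bounds on local intersections}
If $C'\to C$ is a finite cover, then Theorem \ref{thm:main} holds for $C$ and all $S$ if and only if it holds for $C'$ and all $S$. Completing $C$ only adds finitely many points. So we may work in the following situation.

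\begin{setup}\label{setup}
The curve $C$ is smooth, proper and connected, and maps to $M^\Sigma$. Let $C^\circ$, $\Cord$ and $\Css$ be the preimages of $M$, of $U$ and of the supersingular locus. The map $C^\circ\to M$ satisfies the hypotheses of Theorem \ref{thm:main}. After refining $\Sigma$, the boundary points of $C$ lie on strata of codimension one.

Let $\cE$ be the endomorphism ring of the geometric generic fibre of $\cA_{C^\circ}$. After a finite cover, it acts over $C^\circ$. A basis of $\cE$ then defines a map from $C^\circ$ to a connected component $\cY$ of the scheme of tuples of endomorphisms of $\cA$, and $\cY$ is finite and unramified over $\cM$. Replacing $C^\circ$ by the normalization of its image, we assume that $C^\circ\to\cY$ is birational onto its image.
\end{setup}

Let $P\in C(k)$ have local parameter $t$. If $P\in C^\circ$ and $v$ is a formal special endomorphism at $P$, let $d_P(v)\le\infty$ be the supremum of the $n$ such that $v$ lifts to $k[t]/t^n$. If $P$ is a boundary point, use (B2) to define $L_P=\{\lambda\in D:\xi(\lambda)(P)=0\}$. Then $\xi$ extends to a $\bZ_p$-linear map $L_P\otimes\bZ_p\to\widehat E(tk[\![t]\!])$, and we put $d_P(v)=\ord_t\xi(v)$.

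In both cases the sets $\{d_P\ge n\}$ are $\bZ_p$-modules, and $d_P$ is finite on $L_P\setminus\{0\}$. With $L_{P,n}=\{v\in L_P:d_P(v)\ge n\}$, the intersection multiplicity of $C$ and $\Zbar m$ at $P$ is
\begin{equation}\label{eq:local}
l_P(m)=\sum_{v\in L_P,\ Q(v)=m}d_P(v)=\sum_{n\ge1}r_{L_{P,n}}(m).
\end{equation}

\begin{theorem}\label{thm:local}
In Setup \ref{setup}, the following hold as $m\to\infty$ through all integers.
\begin{enumerate}
\item There is $\epsilon_0>0$, depending only on $M$, such that
\[
\sum_{P\in\Css}l_P(m)\le\bigl(c_L(m)-\epsilon_0m^{b/2}\bigr)(C\cdot\omega)+o(m^{b/2}).
\]
\item For each $P\in C\setminus\Css$, in the interior or on the boundary, $l_P(m)\ll_Pm^{(b-1)/2}\log m$.
\item For each $\epsilon>0$ there is $n$ such that, for all large $m$,
\[
\sum_{P\in\Cord}\ \sum_{\substack{v\in L_P,\ Q(v)=m\\ d_P(v)>n}}d_P(v)\le\epsilon m^{b/2}.
\]
\end{enumerate}
\end{theorem}

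For $p\nmid m$, part (1) and the bound $o(m^{b/2})$ in part (2) correspond to \cite[Theorem 3.3]{JS}.

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Theorem \ref{thm:local}]
The upper bound is $N_S(m)\le C\cdot\Zbar m\ll m^{b/2}$. For the lower bound, enlarge $S$ so that it contains $C\setminus\Cord$, and put $c=\epsilon_0(C\cdot\omega)>0$. Proposition \ref{prop:global} and parts (1) and (2) give $\sum_{P\notin S}l_P(m)\ge(c-o(1))m^{b/2}$. Take $n$ from part (3) with $\epsilon=c/2$. Then $nN_S(m)\ge(c/2-o(1))m^{b/2}$.
\end{proof}

\subsection{From pairs to points}
In this subsection $C$ is a curve as in the introduction. List its non-supersingular points with $m(P)<\infty$ as $P_1,P_2,\dots$, in order of increasing $m_i=m(P_i)$, and write $r_i=r_{L_{P_i}}$. The lattice $L_{P_i}$ has rank at most $b$ and minimum $m_i$. By Theorem \ref{thm:main} with $S=\Css$, there is $m_*$ such that
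\begin{equation}\label{eq:pairs}
\sum_ir_i(m)\asymp m^{b/2}\qquad(m\ge m_*).
\end{equation}
Summing the upper bound gives $i\ll m_i^{b/2+1}$. Hence for any finite set $I$ of indices,
\begin{equation}\label{eq:minima}
\sum_{i\in I}m_i^{-b/2}\ll|I|^{2/(b+2)},\qquad\sum_{i\in I}m_i^{1-b/2}\ll|I|^{4/(b+2)}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
Let $I=\{i:P_i\in S\}$. If $m\in\mathcal I(S)$ and $m\ge m_*$, only indices in $I$ contribute to \eqref{eq:pairs}. Lemma \ref{lem:count}(2) and \eqref{eq:minima} give $m^{b/2}\ll m^{b/2-1+\epsilon}|S|^{4/(b+2)}$, which is the bound on $m$. For $X\ge m_*$, sum \eqref{eq:pairs} over $\mathcal I(S)\cap[X,2X]$ and use Lemma \ref{lem:count}(1):
\[
\#(\mathcal I(S)\cap[X,2X])\,X^{b/2}\ll\sum_{i\in I}(X/m_i)^{b/2}\ll X^{b/2}|S|^{2/(b+2)}.
\]
Only $O(\log|S|)$ dyadic intervals meet $\mathcal I(S)$, which gives the bound on $\#\mathcal I(S)$. Finally, the set $S=\{P:m(P)\le X\}$ has $O(X^{b/2+1})$ elements, and $\mathcal I(S)$ contains every $m\le X$.
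\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:points}]
Part (3) is Theorem \ref{thm:uniform} applied to $S=C\cap Z(m)$. There are $O((\delta X)^{b/2+1})$ indices with $m_i\le\delta X$, so Lemma \ref{lem:count}(1) and \eqref{eq:minima} give
\begin{equation}\label{eq:small}
\sum_{m\le2X}\ \sum_{m_i\le\delta X}r_i(m)\ll\delta X^{b/2+1}.
\end{equation}
Thus, for all but $O(\delta X)$ integers $m\in[X,2X]$, at least half of the sum \eqref{eq:pairs} comes from indices with $m_i>\delta X$. Each of these has $r_i(m)\ll\delta^{-(b-1)/2}$, which proves (2).

Now fix a small $\delta$. By \eqref{eq:pairs} and \eqref{eq:small}, the points with $m_i>\delta X$ carry $\gg X^{b/2+1}$ nonzero vectors with $Q\le2X$. Each point carries $O_\delta(1)$ of them. This gives the lower bound in (1), and we have already seen the upper bound. The last assertion of (1) follows because $\#\{P:m(P)=m\}\ll m^{b/2}$ for every $m$.
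\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:K3}]
Let $L_0$ be the orthogonal complement of $\Pic_\eta$ in the K3 lattice, with $Q(\alpha)=-\alpha^2/2$. It has signature $(20-\rho,2)$ and is self-dual at $p$. After a finite cover, the period map sends $C$ to the Shimura variety of $L_0$ and identifies the new classes with the nonzero special endomorphisms \cite{MP15}; compare \cite{MST}. The image is generically ordinary, is not a point, and lies on no special divisor. Under the hypothesis of (2), $L_0$ is maximal, so Theorem \ref{thm:main} applies. In general, passing from $L_0$ to a maximal overlattice changes every $m(P)$ by a bounded factor. So (1) follows from Theorem \ref{thm:points}(1).
\end{proof}

From now on we are in Setup \ref{setup}.

\section{Algebraicity of formal special endomorphisms}\label{sec:alg}
Let $\Lambda$ be the module $\Lambda(y)$ of (O2) for the generic point $y$ of $C$. It is Galois stable, so it is a lisse subsheaf of $T$ over $\Cord$. The completion $k(\!(t)\!)$ at any $P\in C(k)$ is separable over $k(C)$. Hence an element of $k(C)^\sep$ that is a $p^n$-th power in $k(\!(t)\!)^\sep$ is already one, and
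\begin{equation}\label{eq:punctual}
\Lambda\bigl(\Spec k(\!(t)\!)\to U\bigr)=\Lambda.
\end{equation}
This observation is from \cite[\S4]{JS}. In particular, a formal special endomorphism $v$ at an interior point with $d_P(v)=\infty$ extends to $\Spec k[\![t]\!]$ and gives an element of $\Lambda$.

\subsection{Lifting the curve}\label{sub:lift}
By (O1), the ordinary points of the image of $C^\circ$ in $\cY$ lift to characteristic zero. So $p$ is not nilpotent in the local ring of $\cY$ at the generic point of this image. Choose a prime of that ring, maximal among those not containing $p$; the quotient has dimension one. Its closure is an integral closed subscheme $\cC\subset\cY$, flat of relative dimension one over $W$, and the image of $C^\circ$ is a component of its special fibre. Let $\widetilde C$ be the normalization of $\cC\otimes_W\bC$. It is finite over $\cM_\bC$. Each component of $\widetilde C$ dominates $\cC$, so none lies on a special divisor.

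For $\beta,\beta'\in\cE$, consider the operator
\[
a_{\beta,\beta'}(v)=\bm\pi(\beta v\beta')
\]
on the rational realizations of $\bL$ over $\cC$ and over $C^\circ$. Its adjoint is $a_{\beta',\beta}$. Let $F$ be the $\bQ$-algebra generated by these operators on the Betti realization over a component of $\widetilde C$. At a very general point this Hodge structure has no Hodge classes, and so it is simple. By Zarhin's theorem \cite[Theorems 1.5.1 and 1.6]{Za}, $F$ is a totally real or CM field, and the adjoint is complex conjugation. Let $F^+$ be its maximal totally real subfield.

Polynomial relations among the $a_{\beta,\beta'}$, and characteristic polynomials, pass to the de Rham and $\ell$-adic realizations over $\cC$. They pass to $\bL_\cris$ over $C^\circ$ by the Berthelot--Ogus comparison at a lift to $\cC$ of one point. So $F$ acts on all rational realizations, and $F\otimes\bQ_p$ acts faithfully on $\bL_\cris[1/p]$.

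\subsection{The idempotent}
The next proposition is a form of the algebraicity theorem \cite[Theorem 5.1]{JS}, which rests on Jiang's work \cite{J2}. We prove the form we need directly.

\begin{proposition}\label{prop:F}
\begin{enumerate}
\item There is an embedding $\iota:F\to\bQ_p$ whose idempotent $e\in F\otimes\bQ_p$ kills $\Lambda$. Conversely, if $P\in\Cord$, $v\in T_P$ and $ev=0$, then $d_P(v)=\infty$.
\item The operators $a_{\beta,\beta'}$ span $F$ over $\bQ$.
\item We have $[F:\bQ]\le b-1$.
\item If $F^+\ne\bQ$, then $C^\circ=C$ and $\widetilde C$ is compact.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Descend $\Cord\to M$ and $\cE$ to a curve $C_0$ over a finite field. Write $\bH$ and $\bL$ for the resulting $F$-isocrystals on $C_0$. The first is overconvergent \cite{Et}, and semisimple as such \cite[Theorem 1.2]{Pa}. By full faithfulness \cite{Ke}, the same holds for the summand $\bL$ of $\End(\bH)$. The slopes of $\bL$ are $-1,0,1$, with multiplicities $1,b,1$. Let $\bW$ be the simple overconvergent summand that has the slope $-1$.

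The module $\Lambda$ is stable under the Galois group of the function field of $C_0$. The map $\Lambda\otimes\cA[p^\infty]\to\cA[p^\infty]$ is therefore defined over that field, and it extends over $C_0$ by \cite{dJ98}. It defines a unit-root sub-$F$-isocrystal of $\bL$. We now use the theorem of Tsuzuki and D'Addezio \cite[Theorem 1.2.2]{DA}: in an overconvergent $F$-isocrystal with constant slopes, a convergent subobject and the smallest overconvergent subobject containing it have the same part of minimal slope. Thus $\bW$ has no nonzero unit-root subobject, and the projector $\pr_\bW$ kills $\Lambda$.

We claim that $\pr_\bW$ is a $\bQ_p$-linear combination of the $a_{\beta,\beta'}$. Let $\bW^\vee\subset\bL$ be the summand dual to $\bW$, which may equal $\bW$. Then $\bU=(\bW+\bW^\vee)^\perp$ is nondegenerate and unit-root, say of rank $r$. The Clifford product embeds $\bigwedge^r\bU$ in $\End(\bH)$. The square of this rank one object is trivial, so it is trivial on a cover of degree at most two. A generator $\beta$ is an automorphism of $\bH$ on that cover, and
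\[
\beta v\beta^{-1}=(-1)^r(v-2\pr_\bU v)\qquad(v\in\bL).
\]
By de Jong's theorems \cite{dJ95}, \cite[Theorem 2.6]{dJ98}, every endomorphism of $\bH$ on a finite \'etale cover of $C_0$ comes from $\cE\otimes\bQ_p$. This proves the claim when $\bW=\bW^\vee$, as then $\pr_\bW=1-\pr_\bU$. Otherwise $\vartheta=\pr_\bW-\pr_{\bW^\vee}$ is skew. It is thus the commutator with a section of $\bigwedge^2\bL\subset\End(\bH)$, which again comes from $\cE\otimes\bQ_p$. The claim follows from $2\pr_\bW=1-\pr_\bU+\vartheta$.

So $\pr_\bW$ is an idempotent $e\in F\otimes\bQ_p$. The algebra $e(F\otimes\bQ_p)$ acts faithfully on the simple object $\bW$, so it is a field. It also acts on the rank one part of slope $-1$, so it is $\bQ_p$. This gives $\iota$.

For the converse, $(1-e)\bL$ has nonnegative slopes. Its slope zero part is therefore a subobject, and is constant over $k[\![t]\!]$. By \cite{dJ95} some $p^iv$ lifts to $k[\![t]\!]$. Then $q_v^{p^i}=1$ there, and so $q_v=1$.

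(2) Suppose that $x\in F$ is orthogonal to all $a_{\beta,\beta'}$ for the trace form. By the claim, $\iota(x)=\Tr(xe)=0$, so $x=0$.

(3) If $\bL_{B,\bQ}$ had dimension one over $F$, the Hodge line would be an eigenline of flat operators, and $\widetilde C\to\cM_\bC$ would be locally constant. Hence $[F:\bQ]\le(b+2)/2<b$.

(4) Suppose that $C^\circ$ or $\widetilde C$ has a puncture, and let $\mathsf N$ be the logarithm of the monodromy on $\bL_{\ell,\bQ}$. By (B1), $\langle\mathsf Nx,y\rangle$ is a symplectic form on the plane $\bL_{\ell,\bQ}/\ker\mathsf N$. The elements of $F^+$ are self-adjoint for this form, so they act on the plane by scalars. Thus $F^+$ embeds in $\bQ_\ell$ for every $\ell\ne p$. Chebotarev's theorem gives $F^+=\bQ$.
\end{proof}

Let $\fp$ be the prime of $F$ determined by $\iota$. If $F$ is CM, then $\bar\fp\ne\fp$, because $F_\fp=\bQ_p$. If $F=\bQ$ then $\Lambda=0$, and if $F$ is imaginary quadratic then $\Lambda$ lies in the image of $\bar e$. Since $e\bar e=0$ in the second case, we obtain
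\begin{equation}\label{eq:isotropic}
Q|_\Lambda=0\quad\text{whenever }F^+=\bQ.
\end{equation}

\section{Decay in the interior and at the boundary}\label{sec:decay}
Fix $P\in C(k)$, and write $d=d_P$ and $\mathcal L=L_P\otimes\bZ_p$. Constants in this section may depend on $P$. Our goal is the following inequality of Liouville type.

\begin{proposition}\label{prop:liouville}
Every nonzero $v\in L_P$ satisfies $d(v)\ll Q(v)^{(b-1)/2}$.
\end{proposition}

\subsection{Multiplication by $p$}
In the interior, the next lemma is the rule obtained by explicit computation in \cite[\S7]{JS}. We give a short proof that covers all points.

\begin{lemma}\label{lem:growth}
There is an integer $h\ge0$ such that every $v\in\mathcal L$ satisfies $d(pv)\ge p\,d(v)$, and $d(pv)=p\,d(v)+h$ if $d(v)>h$.
\end{lemma}
\begin{proof}
Suppose first that $P$ is a boundary point. As $C$ is generically ordinary, $\widehat E$ has generic height one over $k[\![t]\!]$. So $[p](z)=az^p+O(z^{2p})$ with $a\ne0$, and we take $h=\ord_ta$.

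Now let $P$ be interior. Let $\mathbf L$ be the value of $\bL_\cris$ on $W[\![t]\!]$, and let $\Phi:\mathbf L\to p^{-1}\mathbf L$ be the Frobenius for $t\mapsto t^p$. Let $\phi:\mathbf L/p\to k[\![t]\!]$ be a surjection with kernel $\Fil^0$. The reduction of $p\Phi$ modulo $p$ kills $\Fil^0$, so
\[
\phi(p\Phi y)=a\,\phi(y)^p
\]
for a fixed $a\in k[\![t]\!]$. Here $a\ne0$, because the slope $-1$ occurs at the generic point. Put $h=\ord_ta$.

Suppose that $v$ lifts to $k[t]/t^n$. The kernel of $W[t]/t^{pn}\to k[t]/t^n$ has divided powers, so $v$ has a $\Phi$-invariant realization $y\in\mathbf L/t^{pn}$. The induced divided powers modulo $p$ are nilpotent. By Grothendieck--Messing theory, for $n\le n'\le pn$, the element $v$ lifts to $k[t]/t^{n'}$ if and only if $t^{n'}\mid\phi(y)$.

Take $n=d(v)$, which we may assume finite. Then $\ord_t\phi(y)=n$, and $pv$ lifts to $k[t]/t^{pn}$. The realization of $pv$ in $\mathbf L/t^{p^2n}$ is $p\Phi y$. Indeed, both elements are $\Phi$-invariant and they agree modulo $t$, while $\Phi$ is nilpotent on $t\mathbf L[1/p]/t^{p^2n}$. If $n>h$, then $\ord_t\phi(p\Phi y)=pn+h<p^2n$, and the criterion gives $d(pv)=pn+h$.
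\end{proof}

Let $\mathcal K\subset\mathcal L$ be the saturation of $\{v:d(v)=\infty\}$, and choose a complement $\Gamma$. A nonzero $v\in L_P$ does not lie in $\mathcal K$, so it can be written
\begin{equation}\label{eq:decomp}
v=\kappa+p^j\gamma,\qquad\kappa\in\mathcal K,\quad\gamma\in\Gamma\setminus p\Gamma.
\end{equation}
Choose $s$ such that $p^s>h$ and $d=\infty$ on $p^s\mathcal K$. The function $d$ is locally constant where it is finite, so $d(p^s\gamma)$ is bounded on the compact set $\Gamma\setminus p\Gamma$. It also exceeds $h$. Lemma \ref{lem:growth} now gives
\begin{equation}\label{eq:decay}
d(v)\le d(p^sv)=d(p^{s+j}\gamma)\le p^j\bigl(d(p^s\gamma)+h\bigr)\ll p^j.
\end{equation}

\subsection{Proof of Proposition \ref{prop:liouville} in the interior}
For $v\in L_P$, the number $\langle a_{\beta,\beta'}v,v\rangle$ is a rational multiple of the trace of $\beta v\beta'v\in\End(\cA_P)$, so it is rational. By Proposition \ref{prop:F}(2) there is a unique $Q_F(v)\in F$ with
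\[
\Tr_{F/\bQ}(a\,Q_F(v))=\langle av,v\rangle\qquad(a\in F).
\]
It lies in $F^+$, and it is nonzero for $v\ne0$ because its trace is $Q(v)$. Since $Q_F$ is a quadratic map on $L_P$, its denominators are bounded and its archimedean conjugates are $O(Q(v))$.

By \eqref{eq:punctual} and Proposition \ref{prop:F}(1), $e$ kills $\mathcal K$. With $v$ as in \eqref{eq:decomp},
\[
\iota(Q_F(v))=\langle ev,v\rangle=p^j\langle e\gamma,v\rangle .
\]
If $F$ is totally real, then $e$ is self-adjoint and this equals $p^{2j}\langle e\gamma,\gamma\rangle$. If $F$ is CM, then $Q_F(v)$ has valuation at least $j-O(1)$ at both $\fp$ and $\bar\fp$. In either case
\[
p^{2j}\ll|N_{F/\bQ}Q_F(v)|\ll Q(v)^{[F:\bQ]}\le Q(v)^{b-1},
\]
and \eqref{eq:decay} finishes the proof.\qed

\subsection{Proof of Proposition \ref{prop:liouville} at the boundary}
It suffices to show that $Q$ vanishes on $\mathcal K$. For then \eqref{eq:decomp} gives $p^j\mid Q(v)$, and \eqref{eq:decay} gives $d(v)\ll Q(v)\le Q(v)^{(b-1)/2}$. We have $Q|_\Lambda=0$ by Proposition \ref{prop:F}(4) and \eqref{eq:isotropic}. So, given a nonzero $\lambda\in\mathcal L$ with $d(\lambda)=\infty$, it is enough to find $w\in\Lambda$ with $Q(w)=Q(\lambda)$.

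Let $y:\Spf k[\![t]\!]\to\Spf R$ be the germ of $C$, and let $\xi_y$ be the pullback of $\xi$. We approximate $y$ by germs lying on special divisors. Choose $\lambda_i\in L_P$ with $\lambda_i\equiv\lambda\pmod{p^i\mathcal L}$. Then $\xi_y(\lambda_i)=p^i\tau_i$ with $\tau_i\in\widehat E(tk[\![t]\!])$. Choose a linear form $u:D\to\bZ$ with $u(\lambda)\ne0$. For large $i$, put
\[
\xi_i=\xi_y-u\otimes\bigl(p^i/u(\lambda_i)\bigr)\tau_i .
\]
Then $\xi_i(\lambda_i)=0$, and $\xi_i\to\xi_y$ in the $t$-adic topology. By the formal smoothness in (B2), $\xi_i$ comes from a germ $y_i$, with $y_i\to y$. Put $K=k(\!(t)\!)$. For large $i$, the germ $y_i$ gives a point of $U(K)$ on the divisor $Z(Q(\lambda_i))$. As special divisors are unramified over $M$, there is $w_i\in\Lambda(y_i)$ with $Q(w_i)=Q(\lambda_i)$.

Fix $n$. An \'etale map is a local homeomorphism on points with values in a complete valued field. So there is a finite separable extension $K'/K$ such that, along a subsequence, the points $(y_i,w_i\bmod p^n)$ of $T/p^n$ are $K'$-rational and converge to a point $(y,\bar w)$. After enlarging $K'$, the same holds in an \'etale neighbourhood on which the units of (O2) are defined. Their values at the points of the sequence lie in $K'\cap(K^\sep)^{p^n}=(K')^{p^n}$, which is closed in $K'$. Therefore the Kummer class of $\bar w$ vanishes modulo $p^n$, and $Q(\bar w)\equiv Q(\lambda)\pmod{p^n}$.

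The elements $\bar w\in T_{\bar y}/p^n$ with these two properties form an inverse system of non-empty finite sets. An element $w$ of its limit lies in $\Lambda(y)$, which is $\Lambda$ by \eqref{eq:punctual}, and it has $Q(w)=Q(\lambda)$.\qed

\section{The supersingular contribution}\label{sec:ss}
For $N\ge1$, define the truncated multiplicity
\[
l_P^{\le N}(m)=\sum_{n\le N}r_{L_{P,n}}(m)=\sum_{Q(v)=m}\min(d_P(v),N).
\]

\begin{proposition}\label{prop:head}
There is $\epsilon_0>0$, depending only on $M$, such that for every fixed $N$,
\[
\sum_{P\in\Css}l_P^{\le N}(m)\le\bigl(c_L(m)-\epsilon_0m^{b/2}\bigr)(C\cdot\omega)+o(m^{b/2}).
\]
\end{proposition}

The statement does not involve $\Sigma$, so in this section we take $\Sigma$ independent of $C$. Let $\Mbar$ be the connected component of $M^\Sigma$ to which $C$ maps, and replace $U$ by $U\cap\Mbar$. Fix a very ample divisor $H$ on $\Mbar$ such that $H-\omega$ is ample, the twisted tangent bundle $\mathcal T_{\Mbar}(H)$ is generated by sections $\partial_1,\dots,\partial_s$, and
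\[
H^1(\Mbar,\mathcal T_{\Mbar}(jH))=H^1(\Mbar,\cO(jH))=0\qquad(j\ge1).
\]

\subsection{Differentiating the equation of $Z(m)$}
Consider the sheaf of algebras $\cB=\prod_{I\in\bZ_{\ge0}^s}\cO(|I|H)\,u^I$, which is locally $\cO[\![u_1,\dots,u_s]\!]$. The map $f\mapsto f+\sum(\partial_if)u_i$ is a homomorphism of $k$-algebras $\cO\to\cB/(u)^2$. The obstructions to lifting it lie in sums of the groups $H^1(\mathcal T_{\Mbar}(jH))$, so it lifts to $\theta:\cO\to\cB$. The coefficients of $\theta$ are differential operators, and hence $\theta$ extends to complete local rings.

Let $\Psi_\alpha$ be local equations of $\Zbar m$ on a finite affine cover, with transition functions $g_{\alpha\beta}$. The cocycle $\theta(g_{\alpha\beta})/g_{\alpha\beta}$ has values in $1+(u)$. It is a coboundary because the groups $H^1(\cO(jH))$ vanish. So, after multiplication by units, the $\theta(\Psi_\alpha)$ glue to a series
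\[
\sum_I\Psi_Iu^I,\qquad\Psi_I\in H^0\bigl(\Mbar,\cO(\Zbar m+|I|H)\bigr).
\]
At an interior closed point $x$,
\begin{equation}\label{eq:taylor}
\sum_I\Psi_Iu^I=(\text{unit})\prod_{v\in L_x,\ Q(v)=m}\theta(f_v)\quad\text{in }\widehat\cO_x[\![u]\!].
\end{equation}
The composite $\widehat\cO_x\xrightarrow{\theta}\widehat\cO_x[\![u]\!]\to k[\![u]\!]$ is injective on cotangent spaces, so it preserves orders of vanishing. Thus $\Psi_I(x)\ne0$ for some $I$ with $|I|=\mult_xZ(m)$.

Let $x\in U(k)$. If $v\in L_x$ is exactly divisible by $p^i$, then the same is true in $T_x$, and $q_v-1$ has order $p^i$. By Lemma \ref{lem:count}(1),
\[
\mult_xZ(m)\le\sum_{i\ge0}p^i\,r_{L_x}(m/p^{2i})\ll m^{(b-1)/2},
\]
uniformly in $x$. Choose an integer $\mu\ll m^{(b-1)/2}$ that bounds all these multiplicities. Let $\mathfrak d\subset|\Zbar m+\mu H|$ be the linear system spanned by the spaces $\Psi_I\cdot H^0(\cO((\mu-|I|)H))$ for $|I|\le\mu$. It has no base points on $U$. On the blow-up of its base ideal, we can write the pullback of $\Zbar m+\mu H$ as $\Delta+B$. Here $\Delta$ is base point free, and $B$ is the effective Cartier divisor defined by the base ideal.

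\subsection{The volume of the linear system}
\begin{lemma}\label{lem:volume}
For large $m$ we have $\Delta^b\gg m^{b^2/2}$.
\end{lemma}
\begin{proof}
For $0\le j\le b$, let $Z_j$ be the scheme of tuples $(x,v_1,\dots,v_j)$, where $x\in U$ and the $v_i$ are special endomorphisms with $Q(v_i)=m$ that are linearly independent in $T_x/p$. It is finite and unramified over $U$. By (O1) it is smooth of pure dimension $b-j$.

The system $\mathfrak d$ maps $U$ to a projective space. For an irreducible variety $V$ over $U$, let $\deg V$ be the top self-intersection of the hyperplane class on a compactification of $V$ to which this map extends, and extend $\deg$ additively. Then $\deg Z_0=\Delta^b$ and $\deg Z_b=\#Z_b(k)$.

\emph{Step 1: $\deg Z_j\ge\deg Z_{j+1}$.} Let $V$ be a component of $Z_j$. Choose $I$ with $|I|$ minimal such that $\Psi_I|_V\ne0$; then $|I|\le\mu$. Let $y\in V(k)$, and pull \eqref{eq:taylor} back to the domain $\widehat\cO_{V,y}[\![u]\!]$. The lowest homogeneous part in $u$ of the product is the product of the lowest parts of the factors. If $(y,v)\in Z_{j+1}$, then $f_v|_V\ne0$, so $f_v|_V$ is the lowest part of its factor. Hence $\Psi_I|_V$ is divisible by the product of these $f_v|_V$. That product is the local equation of the pushforward to $V$ of $Z_{j+1}\times_{Z_j}V$. So some member of $\mathfrak d$ cuts out on $V$ a divisor that contains this pushforward. As the hyperplane class is nef, $\deg V\ge\deg(Z_{j+1}\times_{Z_j}V)$. Now sum over $V$.

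\emph{Step 2: $\#Z_b(k)\gg m^{b^2/2}$.} Since $\cM^\Sigma$ is smooth and proper, $\Mbar$ corresponds to a component of $\cM(\bC)$. This component is a quotient of a domain of negative planes in $L'_\bR$, for a lattice $L'$ in the genus of $L$.

Split a hyperbolic plane off $L'/p$. Its orthogonal complement is nondegenerate of dimension $b\ge3$, so it is spanned by its vectors of any prescribed norm, zero included. Choose a basis $\bar v_1,\dots,\bar v_b$ of it with $Q(\bar v_i)\equiv m$. Choose also small neighbourhoods $\Omega_1,\dots,\Omega_b\subset L'_\bR$ of $b$ orthogonal vectors with $Q=1$. We require that every tuple in $\prod\Omega_i$ span a positive $b$-plane, and that the orthogonal complements lie in an open set that embeds in $\cM(\bC)$.

By Hensel's lemma $\sigma_p(\bar v_i+pL'\otimes\bZ_p,m)=p^{-b-1}$. Lemma \ref{lem:circle} therefore gives, for each $i$, at least a constant times $m^{b/2}$ vectors $v_i\in L'$ with $Q(v_i)=m$, $v_i\equiv\bar v_i$ and $v_i/\sqrt m\in\Omega_i$. We obtain $\gg m^{b^2/2}$ distinct complex points $(z,v_1,\dots,v_b)$, where $z$ is the plane orthogonal to the $v_i$.

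The plane $z$ is rational and is hyperbolic over $\bQ_p$. So $\cA_z$ is isogenous to a power of an elliptic curve with CM by a field in which $p$ splits. Hence $z$ reduces to a point $x\in U(k)$. The Gram determinant of the $v_i$ is prime to $p$, so they form a basis of $T_x$, and $(x,v_1,\dots,v_b)\in Z_b(k)$. By (O1), $z$ is then the canonical lift of $x$. Reduction is therefore injective on our tuples.
\end{proof}

\subsection{Proof of Proposition \ref{prop:head}}
By \eqref{eq:class}, there is a constant $c$ such that $cm^{b/2}H-\Zbar m-\mu H$ is ample for large $m$. So $cm^{b/2}H-\Delta$ is an effective class on the blow-up. Since $\Delta$ and $H$ are nef, induction gives $\Delta^{b-1}H\ll m^{b(b-1)/2}$. By Lemma \ref{lem:volume} there is $\epsilon_0>0$ such that the integer $\tau=\lceil\epsilon_0m^{b/2}\rceil$ satisfies
\[
\Delta^b>b\,\Delta^{b-1}\cdot\tau H
\]
for large $m$. Siu's criterion \cite[Theorem 2.2.15]{La}, whose proof works in any characteristic, says that this inequality between nef divisors makes $\Delta-\tau H$ big. Since $\omega$ is big, $a\omega-H$ is also big for some fixed $a$. Thus there is a proper closed subset $\Xi_m\subset\Mbar$, containing $\Mbar\setminus U$, such that every proper curve $C'\to\Mbar$ not mapping into $\Xi_m$ satisfies
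\[
C'\cdot\Delta\ge\tau\,(C'\cdot H)\ge\epsilon_0m^{b/2}(C'\cdot\omega),\qquad C'\cdot H\le a\,(C'\cdot\omega).
\]
Together with \eqref{eq:class} and $\mu=o(m^{b/2})$, this gives
\begin{equation}\label{eq:upper}
C'\cdot B\le\bigl(c_L(m)-\epsilon_0m^{b/2}+o(m^{b/2})\bigr)(C'\cdot\omega),
\end{equation}
where the error term is independent of $C'$.

On the other hand, by \eqref{eq:taylor} each $\Psi_I$ with $|I|\le\mu$ lies in the ideal generated by the products of all but at most $\mu$ of the $f_v$. Hence, for smooth $C'$,
\begin{equation}\label{eq:lower}
C'\cdot B\ge\sum_{P'\in\Css'}\bigl(l_{P'}^{\le N}(m)-\mu N\bigr).
\end{equation}

By (O3), some component $C'$ of a prime-to-$p$ Hecke translate of $C$ maps to $\Mbar$ but not into $\Xi_m$. The curve $C'$ depends on $m$. Its interior is a finite \'etale cover of $C^\circ$, of some degree $\delta$, and $C'\cdot\omega=\delta(C\cdot\omega)$. Let $P'$ be one of the $\delta$ points over $P\in\Css$. The two pullbacks of $\cA$ to the formal neighbourhood of $P'$ are related by a prime-to-$p$ quasi-isogeny that preserves special endomorphisms. So $L_{P',n}\otimes\bZ_p\simeq L_{P,n}\otimes\bZ_p$. At $\ell\ne p$ both lattices become $L\otimes\bZ_\ell$. Thus $L_{P',n}$ lies in the genus of $L_{P,n}$.

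For $P\in\Css$ and $n\le N$, these genera contain finitely many classes in all. By Lemma \ref{lem:circle}, $l_{P'}^{\le N}(m)=l_P^{\le N}(m)+o(m^{b/2})$, uniformly in $C'$ and $P'$. Insert this into \eqref{eq:lower}, compare with \eqref{eq:upper}, and divide by $\delta$.\qed

\section{Multiplicities at ordinary points}\label{sec:ord}
For $P\in\Cord$, call $v\in T_P$ \emph{$j$-deep} if $v\in\Lambda_P+p^jT_P$. We show that only deep vectors have large multiplicity, and that deep vectors contribute little.

\begin{lemma}\label{lem:shallow}
For each $j$ there is $n$ such that, for all but finitely many $P\in\Cord$, every $v\in T_P$ with $d_P(v)\ge p^n$ is $j$-deep.
\end{lemma}
\begin{proof}
Fix $P_0\in\Cord$. By \eqref{eq:punctual}, $d_{P_0}$ is finite, and hence locally constant, on the compact set of vectors that are not $j$-deep. Choose $n\ge j$ with $d_{P_0}<p^n$ on this set. Let $C_n\to\Cord$ be the finite \'etale cover that parametrizes the classes in $T/p^n$ that are not $j$-deep.

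A $p^n$-th power in $k[\![t]\!]$ is constant modulo $t^{p^n}$. So $d_P(v)\ge p^n$ if and only if the units of (O2) at $(P,v\bmod p^n)$ are constant modulo $t^{p^n}$. This says that their Hasse derivatives of orders $1,\dots,p^n-1$ vanish, which is a closed condition on $C_n$. The closed set it defines misses the fibre over $P_0$, and that fibre meets every component. The set is therefore finite.
\end{proof}

Choose a finite set $S_0\subset C$, containing $C\setminus\Cord$, such that at all other points $C^\circ\to\cC$ is an injective immersion, the image meets no other component of $\cC_k$, and the surface $\cC$ is Cohen--Macaulay. Let $\Theta_j(m)$ be the sum of $d_P(v)$ over all $P\notin S_0$ and all $j$-deep $v\in L_P$ with $Q(v)=m$. It decreases with $j$.

\begin{lemma}\label{lem:deep}
We have $\lim_{j\to\infty}\limsup_{m\to\infty}m^{-b/2}\,\Theta_j(m)=0$.
\end{lemma}
\begin{proof}
There is an integer $c\ge1$ such that $c\cO_F$ preserves $T_P$ and $L_P$ for all $P\in\Cord$. Indeed, by Proposition \ref{prop:F}(2) it suffices to treat a fixed multiple of each $a_{\beta,\beta'}$. For $T_P$ this is clear. For $v\in L_P$, a fixed multiple of $\bm\pi(\beta v\beta')$ is an integral Hodge class on the canonical lift, and so is a special endomorphism. Note also that $L_P[1/p]\cap T_P=L_P$, and that $d_P(pv)=p\,d_P(v)$ by (O1).

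\emph{Case 1: $F=\bQ$.} Here $\Lambda=0$, so a $j$-deep vector is $p^jv'$ with $v'\in L_P$. Hence
\[
\Theta_j(m)\le p^j\,\bigl(C\cdot\Zbar{m/p^{2j}}\bigr)\ll p^{j(1-b)}m^{b/2},
\]
where a divisor with non-integral index is zero.

\emph{Case 2: $F$ is imaginary quadratic.} We may assume that $\fp^j$ has a generator $\varpi$. Let $v=\lambda+p^j\gamma\in L_P$ with $\lambda\in\Lambda_P$ and $\gamma\in T_P$, and put $v'=c\varpi^{-1}v\in L_P[1/p]$. We have $\lambda=\bar e\lambda$, and both $\varpi^{-1}\bar e$ and $\varpi^{-1}p^j$ lie in $\cO_F\otimes\bZ_p$. So $v'\in T_P$, and thus $v'\in L_P$. Moreover $Q(v')=c^2m/p^j$. Since $e$ kills $cv-\iota(\varpi)v'$, Proposition \ref{prop:F}(1) gives $d_P(v)\le d_P(cv)=p^jd_P(v')$. Hence
\[
\Theta_j(m)\le p^j\,\bigl(C\cdot\Zbar{c^2m/p^j}\bigr)\ll p^{j(1-b/2)}m^{b/2}.
\]

\emph{Case 3: $F^+\ne\bQ$.} Put $\nu(v)=c\langle ev,v\rangle$. If $v$ is $j$-deep, then $\nu(v)\in p^j\bZ_p$. The function $\nu$ is a $\bQ_p$-linear combination of the traces $\tr(\beta v\beta'v)$. It is therefore locally constant on $\cC\times_\cM\cZ(m)$, and can be computed in any realization.

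Let $P\notin S_0$ and $v\in L_P$ with $Q(v)=m$. The elements $p,f_v$ form a system of parameters of the Cohen--Macaulay ring $\widehat\cO_{\cC,P}$. So $\widehat\cO_{\cC,P}/f_v$ is finite and flat over $W$. Its rank is at least $d_P(v)$, since it surjects onto $k[\![t]\!]/f_v$. Different pairs $(P,v)$ give different connected components of $\cC\times_\cM\cZ(m)$. Consequently $\Theta_j(m)$ is at most the length of the part of $\widetilde C\times_\cM\cZ(m)$ on which $\nu\in p^j\bZ_p$.

By Proposition \ref{prop:F}(4), finitely many closed discs cover $\widetilde C$. Near one of them, trivialize the Betti local system by a lattice $L'$, and let $z(s)$ be a holomorphic generator of the Hodge line. The length at a point $(s,v)$ is the order of vanishing of $\langle v,z(s)\rangle$. For $v\in L'\setminus\{0\}$ these functions are nonzero, and they lie in a finite-dimensional space. By Hurwitz's theorem and compactness, each has a bounded number of zeros on the closed disc. If it has a zero $s$, then $v$ lies in the positive definite space orthogonal to $z(s)$, so $v/\sqrt m$ lies in a fixed compact set. By Lemma \ref{lem:circle}, the disc contributes
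\[
\ll\sigma_p(\Omega_j,m)\,m^{b/2}+o_j(m^{b/2}),\qquad\Omega_j=\{v\in L'\otimes\bZ_p:\nu(v)\in p^j\bZ_p\},
\]
with an implied constant independent of $j$.

It remains to see that $\sigma_p(\Omega_j,m)\to0$ uniformly for $m\in\bZ_p$. This is a continuous function of $m$, because its Fourier transform $\int_{\Omega_j}\psi(aQ(v))\,dv$ is $O_j(|a|_p^{-(b+2)/2})$ and so is integrable. The form $\nu(v)=\frac c2\langle(e+\bar e)v,v\rangle$ is nonzero, and it is degenerate because $F^+\ne\bQ$. Hence it is not a multiple of $Q-m$, and it cuts out a proper subvariety of the geometrically irreducible quadric $Q=m$. This subvariety has measure zero, also when $m=0$. So the functions $\sigma_p(\Omega_j,\cdot)$ decrease pointwise to zero, and the convergence is uniform by Dini's theorem.
\end{proof}

\section{Proof of Theorem \ref{thm:local}}\label{sec:end}
By Proposition \ref{prop:liouville}, the minimum of $L_{P,n}$ is $\gg_Pn^{2/(b-1)}$.

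\subsection*{Supersingular points}
Lemma \ref{lem:count}(3), in rank $b+2\ge5$, gives
\[
l_P(m)-l_P^{\le N}(m)\ll_P\sum_{n>N}m^{b/2}n^{-b/(b-1)}\ll N^{-1/(b-1)}m^{b/2}.
\]
Add this to Proposition \ref{prop:head}, let $m\to\infty$, and then let $N\to\infty$. This proves (1).

\subsection*{Non-supersingular and boundary points}
Here $\rk L_P\le b$. By \eqref{eq:local} and Lemma \ref{lem:count}(1),
\[
l_P(m)\ll_P\sum_{n\ll_Pm^{(b-1)/2}}\frac{m^{(b-1)/2}}n\ll_P m^{(b-1)/2}\log m.
\]
This proves (2).

\subsection*{Varying ordinary points}
Given $\epsilon$, use Lemma \ref{lem:deep} to choose $j$ with $\Theta_j(m)\le\frac\epsilon2m^{b/2}$ for large $m$. Take $n$ from Lemma \ref{lem:shallow}. Outside a finite set of points that does not depend on $m$, every pair $(P,v)$ with $d_P(v)>p^n$ is counted in $\Theta_j(m)$. The ordinary points in that finite set contribute $o(m^{b/2})$ by (2). This proves (3), with $p^n$ in place of $n$.\qed

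\end{document}
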